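\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\title[Floquet bound states in a laser field]{Floquet Bound States in a Monochromatic Laser Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We ask whether a periodic dipole field always ionizes a short-range atom. The Hamiltonian is $-\Delta+V(x)+E(t)\cdot x$, with no smallness assumption on the field.

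We show that the answer is no. For every circularly polarized monochromatic field in the plane we construct a real, radial, real-analytic potential, with stretched exponential decay, that has a square integrable Floquet state. The state lies at the ionization threshold and decays like any prescribed power.

We also show that the tail of the potential is indispensable. In every dimension $d\ge2$, a bounded potential of compact support has no Floquet bound state and ionizes completely, for all nonzero amplitudes, all frequencies and all polarizations.
\end{abstract}
\maketitle

\section{Introduction}

Under periodic forcing a bound state usually turns into a resonance. The associated Gamow vector is a Floquet solution with complex quasi-energy, and its width is the ionization rate (cf. \cite{Ya,Hu}). A square integrable Floquet solution, or \emph{Floquet bound state}, has no width and describes an electron that never leaves. The basic nonperturbative question is whether such states can exist in a laser field, which in the dipole approximation adds $E(t)\cdot x$ to the Hamiltonian. They are generally not expected to. There is one ionization channel for each sufficiently large number of absorbed photons, and a bound state must radiate into none of them.

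Weak dipole fields were treated in \cite{Ya}, and the spectral theory for fields of any size is developed in \cite{MS}. Complete ionization at arbitrary strength is known for a delta potential with harmonically varying strength \cite{CCLR}, whose Gamow expansion was obtained in \cite{Hu}. It is also known for the Coulomb potential with certain compactly supported forcings \cite{CLT}, and for a one-dimensional delta potential in a dipole field \cite{CLS}. To our knowledge, the last is the only published result of this kind for a dipole field. Floquet bound states do occur when the time dependence or the shape of the forcing is specially designed \cite{CCLR,RCL,MSW}. In a monochromatic dipole field only the static potential can be designed, and we know of no earlier example with a decaying potential.

In this paper we give such an example, with a potential of Schwartz class. We also prove that no example has compact support when $d\ge2$. The construction closes the channels with oscillating bumps placed farther and farther out, an idea used for embedded eigenvalues in \cite{Na,Si}, and it converges by an iteration with shrinking strips of analyticity as in \cite{Mo}. The new difficulty is that a small bump couples the bound state to the $n$-photon channel only with a factorially small amplitude. We overcome it by building, and then dismantling, a ladder of auxiliary waves. For compact support we take from \cite{CLS} the idea of continuing the solution to complex time, and combine it with complex null frequencies as in \cite{SU}.

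\section{Setting and Main Results}\label{sec:main}

We consider the Schr\"odinger equation
\begin{equation}\label{eq:ori}
i\partial_t\psi=\big(-\Delta+V(x)+E(t)\cdot x\big)\psi,\qquad x\in\RR^d,
\end{equation}
where $V$ is real and bounded, and $E$ is a real trigonometric polynomial with period $2\pi/\omega$ and mean zero. A Floquet bound state is a nonzero solution in $C(\RR;L^2)$ such that $e^{i\lambda t}\psi$ has period $2\pi/\omega$ for some $\lambda\in\RR$. The system \emph{ionizes completely} if $\int_B|\psi(x,t)|^2dx\to0$ as $t\to\infty$, for every $L^2$ solution and every ball $B$.

\begin{Theorem}\label{thm1}
Let $d=2$ and $E(t)=\mathcal E(\cos\omega t,\sin\omega t)$, where $\mathcal E>0$ and $\omega>0$ are arbitrary. Let $\mu\ge2$ be an integer. There is a real, radial, real-analytic potential $V$ with
\[
|\partial^\beta V(x)|\le C_\beta\exp\big(-|x|^{1/1200}\big)\quad\text{for all }\beta,
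\]
for which \eqref{eq:ori} has a Floquet bound state. This state satisfies $|\psi(x,t)|\le C(1+|x|)^{-\mu}$. Moreover, $\sup|V|$ can be taken arbitrarily small.
\end{Theorem}

\begin{Theorem}\label{thm2}
Let $d\ge2$, let $V$ have compact support, and let $E\not\equiv0$. Then \eqref{eq:ori} has no Floquet bound state, and the system ionizes completely.
\end{Theorem}

\begin{Remark}
The quasi-energy in Theorem \ref{thm1} is the ionization threshold $\mathcal E^2/\omega^2$. Theorem \ref{thm2} excludes all quasi-energies, thresholds included. We have not tried to optimize the exponent $1/1200$.
\end{Remark}

We rescale $x$ and $t$ so that $\omega=1$, and write $\TT=\RR/2\pi\ZZ$. Let $b(t)$ and $a(t)$ be the periodic functions of mean zero with $b'=E$ and $a'=2b$. The Kramers--Henneberger substitution
\[
\psi(x,t)\mapsto e^{-ib(t)\cdot x-i\int_0^t|b|^2}\,\psi(x+a(t),t)
\]
takes solutions of
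\begin{equation}\label{eq:kh}
i\partial_t\psi=-\Delta\psi+V(x-a(t))\psi
\end{equation}
to solutions of \eqref{eq:ori}. It preserves Floquet bound states and complete ionization, so we work with \eqref{eq:kh} from now on.

\section{Proof of Main Results}

Sections \ref{sub:rad}--\ref{sub:pf1} contain the proof of Theorem \ref{thm1}. After a shift of time we have there $a(t)=\alpha(\cos t,\sin t)$ with $\alpha>0$, and constants $C$ depend only on $\alpha$ and $\mu$. Sections \ref{sub:an}--\ref{sub:pf2} contain the proof of Theorem \ref{thm2} and can be read independently.

\subsection{The radial system}\label{sub:rad}

We regard a radial potential as an even function of one variable, and set
\[
V_\nu(r)=\frac1{2\pi}\int_0^{2\pi}V(s(r,\theta))e^{-i\nu\theta}d\theta,\qquad
s(r,\theta)=(r^2+\alpha^2-2\alpha r\cos\theta)^{1/2}.
\]
These coefficients are real. In polar coordinates $(r,\vartheta)$ we look for a solution
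\begin{equation}\label{eq:ans}
\psi=r^{-1/2}\sum_{n\in\ZZ}v_n(r)\,e^{i(n+\mu)\vartheta-int}
\end{equation}
with real $v_n$. Equation \eqref{eq:kh} becomes $(\cL+V)v=0$, where
\[
(\cL v)_n=-v_n''+\frac{(n+\mu)^2-\frac14}{r^2}\,v_n-nv_n,\qquad (Vv)_n=\sum_mV_{n-m}v_m .
\]
The channels $n>0$ are open and the channels $n<0$ are closed. In channel $0$ the free solutions are $r^{1/2\pm\mu}$. For vectors and for potentials we write
\[
|v(r)|_\tau=\sum_ne^{\tau|n|}|v_n(r)|,\qquad\text{so that}\qquad |Vv|_\tau\le|V|_\tau|v|_\tau .
\]

We need a right inverse $G=(G_n)$ of $\cL$. Let $k_n=\sqrt n$ be positive or positive imaginary, and let $r_<$, $r_>$ be the smaller and the larger of $r,r'$. For $n\neq0$ we use the real part of the outgoing resolvent,
\[
G_n(r,r')=\sqrt{rr'}\;\Re\int_0^{2\pi}\tfrac i4H_0^{(1)}\big(k_n|re^{i\theta}-r'|\big)\cos((n+\mu)\theta)\,d\theta .
\]
For $n=0$ we take
\[
G_0(r,r')=\frac1{2\mu}\Big(r_<^{1/2+\mu}r_>^{1/2-\mu}-r^{1/2+\mu}(r')^{1/2-\mu}1_{r'\ge1}\Big).
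\]
Since $|H_0^{(1)}(k_nx)|\le Cx^{-1/2}$ and $|re^{i\theta}-r'|\ge r_>|\sin\theta|$, we have for all $n$
\begin{equation}\label{eq:Gam}
|G_n(r,r')|\le\Gamma(r,r'):=Cr_<^{1/2}+1_{1\le r'\le r}\Big(\frac r{r'}\Big)^{\mu}(r-r')\le Cr^{1/2}(1+r)^{\mu+1}.
\end{equation}
Each $G_n$ comes from a fundamental solution in the plane, plus a harmonic polynomial if $n=0$. Hence, for integrable $f$, the equation $\cL Gf=f$ holds for the associated functions \eqref{eq:ans} in the sense of distributions on all of $\RR^2$, including the origin.

\subsection{Rings}

Each stage of the construction depends on a large integer $N$, through the parameters
\begin{equation}\label{eq:par}
\begin{gathered}
\tau=1+N^{-1/4},\qquad \ell=N^{50},\qquad D=\ell^2,\qquad R=N^{110},\\
\ep=e^{-N^{2/3}},\qquad \eta=e^{-N^{1/10}} .
\end{gathered}
\end{equation}
All statements below hold for $N$ sufficiently large, depending on $\alpha$ and $\mu$.

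Let $\gamma(s)=\pi^{-1/2}\ell^{-1}e^{-s^2/\ell^2}$. A \emph{ring} with center $c\in[2R+5D,3R-5D]$, frequency $\xi\in[0,2\sqrt N]$ and amplitude $z\in\CC$ is the even entire function $U(s)=Y(s)+Y(-s)$, where
\[
Y=Y^++Y^-,\qquad Y^+(s)=\tfrac12ze^{i\xi s}\gamma(s-c),\qquad Y^-(s)=\tfrac12\bar ze^{-i\xi s}\gamma(s-c).
\]
It is real on the real line. We call $\rho=|z|e^{\alpha\xi\sinh\tau}$ its \emph{strength} and $I=[c-D,c+D]$ its \emph{core}. Near the core, $Y_\nu$ and $Y_\nu^\pm$ are defined like $V_\nu$, using the branch $s\approx r$.

\begin{Lemma}\label{ring}
Let $\Phi(r)=\ell^{-1}e^{-(r-c)^2/2\ell^2}$.

(1) For all $r>0$ we have $|U(r)|_\tau\le C\sqrt N\rho\,\Phi(r)$. Moreover, $\int_0^\infty|U-1_IY|_\tau\,dr\le\rho e^{-D/4}$.

(2) For $r\in I$ and complex $|y|\le\ell$ we have $|Y^\pm(r+y)|_\tau\le C\sqrt N\rho\,|e^{\pm i\xi y}|\,\Phi(r)$.

(3) For $r\in I$,
\[
Y_\nu(r)=J_\nu(\alpha\xi)\,\gamma(r-c)\,\Re\big(z(-i)^\nu e^{i\xi r}\big)+O\big(\ell^{-1}\rho e^{-\tau|\nu|}\Phi(r)\big).
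\]
\end{Lemma}

\begin{proof}
We have $s^2=\zeta\cdot\zeta$ with $\zeta=(r-\alpha\cos\theta,\alpha\sin\theta)$. Every $\zeta\in\CC^2$ satisfies $|\Im\sqrt{\zeta\cdot\zeta}|\le|\Im\zeta|$. Hence, for $|\Im\theta|\le3$,
\[
|\Im s|\le\alpha\sinh|\Im\theta|,\qquad \big||\Re s|-r\big|\le C .
\]
It follows that $|U(s)|\le C\rho\Phi(r)$ for $|\Im\theta|\le\tau+N^{-1/2}$. Shifting the $\theta$ contour gives $|U_\nu|\le C\rho\Phi e^{-(\tau+N^{-1/2})|\nu|}$, and summation over $\nu$ gives the first bound. The second follows because $\Phi\le e^{-|r-c|/2}$ off $I$, while $|Y(-s)|\le C\rho e^{-R}$ on $I$.

For $r\in I$ and $|y|\le\ell$ we have $s(r+y,\theta)=r+y-\alpha\cos\theta+O(1/R)$, so the same shift proves (2). For (3), replace $\gamma(s-c)$ by $\gamma(r-c)$ and $e^{\pm i\xi s}$ by $e^{\pm i\xi(r-\alpha\cos\theta)}$. The error is $O(\ell^{-1}\rho\Phi)$ for $|\Im\theta|\le\tau$. Then use $e^{-ix\cos\theta}=\sum_\nu(-i)^\nu J_\nu(x)e^{i\nu\theta}$.
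\end{proof}

\subsection{Passage through one ring}\label{sub:pass}

For $1\le|n|\le N$, the free equation in channel $n$ has analytic solutions
\[
h_n^\pm(r)=e^{\pm ik_nr}\big(1+O(N^2/|r|)\big),\qquad|r|\ge R,\quad|\arg r|\le\pi/4 .
\]
They are multiples of $\sqrt r$ times Hankel or modified Bessel functions, and the error bounds are those of \cite[\S10.17, \S10.40]{DLMF}. In channel $0$ we use $e_\pm(r)=(r/R)^{1/2\pm\mu}$.

A \emph{state} is a vector $A=(A_+,A_-,A_1,\dots,A_N)\in\RR^2\times\CC^N$. It represents the free solution $v^A$ with components
\[
v_0^A=A_+e_++A_-e_-,\qquad v_n^A=e^{-\tau n}\,\Re(A_nh_n^+)\quad(1\le n\le N),
\]
and all other components zero. We write $A_0=(A_+,A_-)$, and $|A|$ for the sum of the moduli of all entries.

Let $\Pi$ be the projection onto the channels $|n|\le N$. On these channels we define a second right inverse $\sG$ of $\cL$, which integrates outward when $n\ge0$:
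\begin{align*}
\sG_n(r,r')&=\frac{h_n^-(r)h_n^+(r')-h_n^+(r)h_n^-(r')}{2ik_n}\,1_{r'<r}&&(n\ge1),\\
\sG_0(r,r')&=\frac R{2\mu}\big(e_-(r)e_+(r')-e_+(r)e_-(r')\big)1_{r'<r},\\
\sG_n(r,r')&=\frac{h_n^-(r_<)h_n^+(r_>)}{2|k_n|}&&(n\le-1).
\end{align*}
These kernels are real and continuous. For $r,r'\in I$ they extend analytically under a common shift $(r,r')\mapsto(r+y,r'+y)$, $|y|\le\ell$, and remain bounded by $CD$.

Given a ring with $\rho\le N^{-109}$ and a state $A$, we solve
\begin{equation}\label{eq:loc}
v=v^A-\sG\,\Pi(1_IYv)
\end{equation}
by iteration. The iteration converges in $\sup_I|\cdot|_\tau$ by Lemma \ref{ring}, since $ND\rho\le N^{-8}$, and $|v-v^A|_\tau\le ND\rho|A|$ on $I$. The closed components of $v$ decay at least like $e^{-\mathrm{dist}(r,I)}$. The other components equal $v^A$ to the left of $I$. To the right of $I$ they equal $v^{A'}$, where
\begin{equation}\label{eq:out}
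A_n'=A_n+\frac{e^{\tau n}}{ik_n}\int_Ih_n^-\,(Yv)_n\,dr,\qquad A_\pm'=A_\pm\pm\frac R{2\mu}\int_Ie_\mp\,(Yv)_0\,dr .
\end{equation}
The outgoing state $A'$ is real-linear in $A$ and continuous in $z$. We write $A'=A+\sum_{p\ge1}S_pA$, where $S_p$ contains $p$ factors of $Y$.

\begin{Lemma}\label{pass}
Let $\xi=\sqrt n+\sqrt m$, with integers $0\le m,n\le N$.

(1) We have $\sum_{n'\ge1}|(S_pA)_{n'}|+R^{-1}|(S_pA)_0|\le N\rho(ND\rho)^{p-1}|A|$.

(2) Let $A$ be supported in one channel $m'\ge0$, and let $n'\ge1$. Then $|(S_pA)_{n'}|\le2^{-p}e^{-N^2}|A|$, unless
\begin{equation}\label{eq:res}
\sqrt{n'}=\pm\sqrt{m'}+q\xi\quad\text{for some integer }|q|\le p .
\end{equation}

(3) Let $n\ge1$ and let $A$ be supported in channel $m$. Put $\beta=\overline{A_m}$ if $m\ge1$, and $\beta=2v_0^A(c)$ if $m=0$. Then
\[
(S_1A)_n=\Lambda z\beta+O(\ell^{-1}\rho|A|),\qquad \Lambda=\frac{(-i)^{n-m}}{4i\sqrt n}\,e^{\tau(n-m)}J_{n-m}(\alpha\xi).
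\]

(4) If $\xi=0$, $z$ is real and $A$ is supported in channel $0$, then
\[
(S_1A)_\pm=\pm\frac R{2\mu}\,z\,e_\mp(c)\,v_0^A(c)+O(R\ell^{-1}|z||A|).
\]
\end{Lemma}

\begin{proof}
Part (1) follows from Lemma \ref{ring}(2) and $|\sG_n|\le CD$. The constants, including a factor $2$ for each splitting $Y=Y^++Y^-$, are absorbed by $N/\sqrt N$.

For (3) and (4), insert Lemma \ref{ring}(3) and the asymptotics of $h^\pm_n$ into \eqref{eq:out}, and note that $|J_\nu(\alpha\xi)|\le e^{\alpha\xi\sinh\tau-\tau|\nu|}$. In (3) one term has total frequency $-k_n+\xi-k_m=0$. The others are integrals of $\gamma$ against frequencies of modulus at least $1$, and go into the error. The relative variation of $e_\pm$ across the Gaussian is $O(\ell/R)$.

We turn to (2). For $p\ge N^2$ it follows from (1). Let $p<N^2$. Split each $Y$ into $Y^\pm$ and, if $m'\ge1$, split $v^A$ into multiples of $h_{m'}^\pm$. Then $(S_pA)_{n'}$ is a sum of integrals $\int_{I^p}\mathcal F(r_1,\dots,r_p)$, where $\mathcal F$ is a product
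\[
h^-_{n'}(r_1)\,Y^\pm(r_1)\,\sG(r_1,r_2)\,Y^\pm(r_2)\cdots Y^\pm(r_p)\,h^\pm_{m'}(r_p)
\]
with a constant coefficient, summed over the intermediate channels. If $m'=0$, the last factor is $v_0^A$. Let $q$ be the number of factors $Y^+$ minus the number of factors $Y^-$, and put
\[
\delta=-\sqrt{n'}\pm\sqrt{m'}+q\xi .
\]
This is an algebraic integer of degree at most $16$, with conjugates bounded by $N^3$. If \eqref{eq:res} fails, its norm is a nonzero integer, and so $|\delta|\ge N^{-45}$.

Consider $\Theta(y)=\int_{I^p}\mathcal F(r_1+y,\dots,r_p+y)$ for $|y|\le\ell$. By Lemma \ref{ring}(2), it obeys the bound used in (1), multiplied by $|e^{i\delta y}|$. At $y_0=i\ell\,\mathrm{sgn}\,\delta$ this factor is at most $e^{-N^5}$. The integrand is Lipschitz in $(r_1,\dots,r_p)$, and its $y$ derivative is the sum of its $r_i$ derivatives. Thus $\Theta'(y)$ is a sum of $2p$ boundary integrals, each containing the value $\Phi(c\pm D)\le e^{-D/2}$. Since $|e^{i\delta y}|\le1$ on the segment $[0,y_0]$, we conclude that $\Theta(0)$ obeys the bound used in (1), multiplied by $e^{-N^5}+2p\ell e^{-D/2}$. This proves (2).
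\end{proof}

\subsection{The ladder}

By Lemma \ref{pass}, a ring can change the amplitude in channel $n$ provided a wave is present in channel $m$. We now choose such a \emph{parent} $m=m(n)$ for each open channel.

\begin{Lemma}\label{tree}
There are an ordering of $\{1,\dots,N\}$ and parents $m=m(n)\in\{0,\dots,N\}$ with the following properties. We put $\xi=\sqrt n+\sqrt m$.

(1) A nonzero parent precedes its child, and every channel reaches $0$ after at most $C\sqrt N$ steps $n\mapsto m(n)$.

(2) We have $e^{\tau(n-m)}|J_{n-m}(\alpha\xi)|\ge N^{-1}e^{\alpha\xi\sinh\tau}$.

(3) Let $m\ne0$. If $m'\ge0$ and $n'\ge1$ satisfy \eqref{eq:res} for some $p$, then $m'=n'$, or $\{m',n'\}=\{m,n\}$, or both $m'$ and $n'$ come after $n$ in the ordering.
\end{Lemma}

\begin{proof}
Fix a large prime $n_1\ge4\alpha^2$, depending only on $\alpha$. Put $n_1$ first, and the other channels in increasing order. Define
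\[
m(n)=n_1\quad\text{if }n<\alpha^2,\qquad m(n)=0\quad\text{if }\alpha^2\le n\le n_1 .
\]
In these finitely many cases $0<\alpha\xi\le|n-m|$. The first positive zero of $J_\nu$ exceeds $\nu$, so $J_{n-m}(\alpha\xi)\ne0$, and (2) holds for large $N$.

For $n>n_1$ let $m_*$ be the integer part of $(\sqrt n-\alpha\cosh\tau)^2$. Choose $m\in\{m_*,m_*+1\}$ so that $nm$ is not a square. This is possible because $m_*(m_*+1)$ is not a square. If $n_1$ is large, then $m>n/4$ and $\sqrt n-\sqrt m\ge\alpha$, which gives (1). Also $\nu=n-m$ satisfies $\nu=\alpha\xi\cosh\tau+O(1)$. Debye's formula \cite[(10.19.3)]{DLMF} states that, for $\nu=x\cosh\sigma\to\infty$,
\[
J_\nu(x)\sim(2\pi\nu\tanh\sigma)^{-1/2}e^{x\sinh\sigma-\nu\sigma},
\]
uniformly for $\sigma$ in compact subsets of $(0,\infty)$. Here $x=\alpha\xi$ and $\sigma=\tau+O(1/\nu)$, and (2) follows.

Whenever $m\neq0$, the integers $n$ and $m$ have different squarefree parts. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. Hence \eqref{eq:res} gives $m'=n'$ if $q=0$, and $\{m',n'\}=\{q^2m,q^2n\}$ otherwise. For $|q|\ge2$, both of these numbers exceed $n$ and differ from the prime $n_1$. This proves (3).
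\end{proof}

Let $A^\circ$ be the state with $A^\circ_-=1$ and all other entries $0$. It represents the decaying solution $e_-$.

\begin{Proposition}\label{layer}
(1) Suppose $|A-A^\circ|\le\ep^{0.9}$. There are $2N+1$ rings, with centers $2R+5kD$ $(1\le k\le2N+1)$ and strengths at most $\eta^{1/2}$, that take $A$ successively to a state $A'$ with
\begin{equation}\label{eq:fin}
A_+'=0,\qquad\sum_{n\ge1}|A_n'|\le\ep^{1.15}.
\end{equation}
All intermediate states, and $A'$ itself, are within $\eta^{1/3}$ of $A^\circ$.

(2) Suppose $v^A=e_+$. There is a ring with center $2R+5D$, frequency $0$ and strength at most $2\mu/R$ that takes $A$ to a state satisfying \eqref{eq:fin} and $1\le A_-'\le C$.
\end{Proposition}

\begin{proof}
(1) Call $n$ a \emph{seed} if $m(n)=0$. Define
\[
b_0=1,\qquad b_n=\ep^{0.6}\ \text{ for a seed},\qquad b_n=\eta\,b_{m(n)}\ \text{ otherwise}.
\]
By Lemma \ref{tree}(1) and \eqref{eq:par}, we have $\ep^{0.7}\le b_n\le\ep^{0.6}$ for $n\ge1$.

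The first $N$ rings \emph{charge} the channels in the order of Lemma \ref{tree}: the ring for channel $n$ sets $A_n=b_n$. The next $N$ rings \emph{discharge} them in the reverse order: the ring for channel $n$ sets $A_n=0$. In both phases this ring has frequency $\xi=\sqrt n+\sqrt m$, where $m=m(n)$, and strength at most $\rho_n=N^2b_n/b_m$. When it acts, the channels before $n$ are charged and those after $n$ are not. We show by induction that the following hold throughout:
\begin{itemize}
\item[(a)] $|A_+|+|A_--1|\le\eta^{1/2}$;
\item[(b)] $b_{n'}/2\le|A_{n'}|\le2b_{n'}$ for every charged channel $n'$;
\item[(c)] the sum of $|A_{n'}|$ over the uncharged open channels is at most $\ep^{0.8}$ in the first phase, and at most $\ep^{1.16}$ in the second.
\end{itemize}

Consider the ring for channel $n$, with any $z$ such that $\rho\le\rho_n$. By Lemma \ref{pass}(1), it changes $A_0$ by at most $CRN^3\eta$.

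Suppose $n$ is not a seed, so that $\rho_n=N^2\eta$. Apply Lemma \ref{pass}(2) and Lemma \ref{tree}(3). Up to a total error $\ep^2$, channel $0$ feeds no open channel, the channels $n$ and $m$ are fed only by $n$ and $m$, each other charged channel is fed only by itself, and the channels after $n$ are fed only by each other. So each charged $A_{n'}$ with $n'\neq n$ changes by at most $N^4\eta\,b_{n'}$. The sum over the channels after $n$ grows at most by a factor $1+N^4\eta$ and an additive term $\ep^2$.

Suppose $n$ is a seed, so that $\rho_n=N^2\ep^{0.6}$. All open amplitudes are $O(\ep^{0.6})$. Their contributions, and the terms with $p\ge2$, add up to at most $N^C\ep^{1.2}$. For $p=1$ and $m'=0$, condition \eqref{eq:res} forces $n'=n$. So the open channels other than $n$ change by at most $\ep^{1.19}$ in total.

In both cases these estimates and Lemma \ref{pass}(3) give
\[
A_n'=A_n+\Lambda z\beta+\mathcal R(z),\qquad|\mathcal R(z)|\le b_n,
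\]
because $\ell^{-1}\rho_nb_m$, $N^2D\rho_n^2b_m$, $N\rho_nb_n$ and $\ep^{1.19}$ are all $o(b_n)$. By (a) and (b) we have $|\beta|\ge b_m/C$. By Lemma \ref{tree}(2), on the circle $\rho=\rho_n$,
\[
|\Lambda z\beta|\ge\tfrac14N^{-3/2}\rho_n|\beta|\ge4b_n .
\]
Let $A^*\in\{b_n,0\}$ be the desired value. Then $|A^*-A_n|\le2b_n$ by (b) and (c). The continuous map $z\mapsto(A^*-A_n-\mathcal R(z))/(\Lambda\beta)$ therefore sends the disc $\rho\le\rho_n$ into itself. By Brouwer's theorem it has a fixed point, for which $A_n'=A^*$.

Adding the changes over at most $2N$ rings proves (a), (b) and (c). For (c) in the second phase, note that no open channel is uncharged at its start, and that each channel is set exactly to zero when it is discharged.

The last ring has $\xi=0$ and real $z$ with $|z|\le\eta^{1/2}$. Now \eqref{eq:res} means $m'=n'$, so the open amplitudes stay below $\ep^{1.15}$ in total. By Lemma \ref{pass}(1) and (4),
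\[
A_+'=A_++Rz\Big(\frac{e_-(c)^2}{2\mu}+o(1)\Big).
\]
This changes sign on the interval, so it vanishes for some $z$. The change in $A_-$ is $O(RN\eta^{1/2})$, which is $o(\eta^{1/3})$.

(2) Take $z$ real with $|z|\le4\mu/c$. The open amplitudes of $A'$ add up to at most $Ne^{-N^2}$, by Lemma \ref{pass}(2). Since $e_+e_-=r/R$, parts (1) and (4) of that lemma give
\[
A_+'=1+\frac{cz}{2\mu}+o(1),\qquad A_-'=-\frac{Rz}{2\mu}\Big(\frac cR\Big)^{1+2\mu}+o(1).
\]
So $A'_+=0$ at some $z=-(2\mu+o(1))/c$, and there $A_-'=(c/R)^{2\mu}+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sub:pf1}

Fix a large $N_0$ and let $N_{j+1}=\lceil1.1N_j\rceil$. We attach the index $j$ to the parameters \eqref{eq:par} formed with $N_j$. They satisfy
\begin{equation}\label{eq:gap}
(\tau_j-\tau_{j+1})N_j\ge\tfrac1{50}N_j^{3/4},\qquad\ep_{j+1}\ge\ep_j^{1.1},\qquad10^4R_j\le R_{j+1}\le10^5R_j .
\end{equation}
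Residuals are measured in the norms
\[
\|F\|_j=\int_0^\infty|F(r)|_{\tau_j}\,e^{\max(r-R_j,0)}\,dr .
\]

We construct potentials $V^j$ and real functions $v^j$, $j\ge1$. The potential $V^1$ is the ring of Proposition \ref{layer}(2) with $N=N_0$. The difference $V^{j+1}-V^j$ is a sum of rings as in Proposition \ref{layer}(1) with $N=N_j$. For $r\ge R_j$, the function $v^j$ equals $\kappa_jr^{1/2-\mu}$ in channel $0$ and vanishes in the other channels. Moreover,
\begin{gather}
\|(\cL+V^j)v^j\|_j\le\ep_j,\label{eq:ind}\\
|v^{j+1}(r)-v^j(r)|_{\tau_j}\le R_j^C\eta_j^{1/3}\,r^{1/2}(1+r)^{-\mu}.\label{eq:inc}
\end{gather}
The function $v^1$ will satisfy $|v^1|_{\tau_0}\le C$ and $1\le\kappa_1R_0^{1/2-\mu}\le C$. By \eqref{eq:inc} we then have $|v^j|_{\tau_j}\le C$ and $\kappa_1/2\le\kappa_j\le2\kappa_1$ at every stage.

We describe the step from $j$ to $j+1$ first, and drop the index $j$ from the parameters.

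\smallskip
\emph{Step 1: moving the residual outward.} Let $V=V^j$, $F=(\cL+V)v^j$ and $\sV=|V|_\tau$. By Lemma \ref{ring}(1) and \eqref{eq:gap}, we have $\sV(r)\le e^{-2r}$ for $r\ge R$. We also have
\[
\iint\sV(r)\,\Gamma(r,r')^2\,\sV(r')\,dr\,dr'\le\tfrac14 .
\]
Indeed, the first ring has strength $O(1/R_0)$ and width $\ell_0$, so by \eqref{eq:Gam} it contributes $O(N_0R_0^{-1}+N_0\ell_0^2R_0^{-2})$. The terms involving other rings contribute at most $\sum_{i\ge1}R_i^C\eta_i^{1/2}$.

The equation $u=-G(F+Vu)$ can thus be solved by contraction in the norm $(\int\sV|u|_\tau^2\,dr)^{1/2}$. Put $f=-F-Vu$. Then $u=Gf$ and $F=-(1+VG)f$, and \eqref{eq:Gam} gives $\|f\|_j\le R^C\ep$. Let
\[
f^\flat=1_{r\le2R}\,\Pi f,\qquad\tilde v=v^j+Gf^\flat .
\]
By \eqref{eq:gap}, we have $\|f-f^\flat\|_{j+1}\le(e^{-N^{3/4}/50}+e^{-R})\|f\|_j$. The operator $VG$ has norm at most $R^C$ for $\|\cdot\|_{j+1}$. Hence
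\begin{equation}\label{eq:til}
\|(\cL+V)\tilde v\|_{j+1}=\|(1+VG)(f-f^\flat)\|_{j+1}\le\ep^2 .
\end{equation}
Also $|\tilde v-v^j|_\tau\le R^C\ep\,r^{1/2}(1+r)^{\mu+1}$.

For $r>2R$ we have $\cL\tilde v=0$. The closed components of $\tilde v$ are multiples of the decaying solutions $h_n^+$. The other components equal $\kappa_jR^{1/2-\mu}v^A$ for a state $A$ with $|A-A^\circ|\le R^C\ep\le\ep^{0.9}$.

\smallskip
\emph{Step 2: absorbing the waves.} Add to $V$ the rings that Proposition \ref{layer}(1) provides for this state $A$. This defines $V^{j+1}$.

Let $v^{j+1}=\tilde v$ for $r\le2R$. Continue it outward through the rings, using the solutions of \eqref{eq:loc} multiplied by $\kappa_jR^{1/2-\mu}$. Use smooth cutoffs on unit intervals to remove three things: the closed components of $\tilde v$ at $r=2R+D$, the closed components of each solution of \eqref{eq:loc} at distance $D$ from its core, and the open components at $r=3R-1$. Since $A'_+=0$, the function $v^{j+1}$ has the required form for $r\ge3R$. Estimate \eqref{eq:inc} follows from Step 1 and Proposition \ref{layer}(1).

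The residual $(\cL+V^{j+1})v^{j+1}$ is the sum of the following terms.
\begin{itemize}
\item[(i)] The term \eqref{eq:til}.
\item[(ii)] The term $V(v^{j+1}-\tilde v)$. It is supported in $r\ge2R$, where $\sV\le e^{-2r}$.
\item[(iii)] For each new ring, $(U-1_IY)v^{j+1}$. This is $O(e^{-D/4})$ by Lemma \ref{ring}(1).
\item[(iv)] For each new ring, $(1-\Pi)1_IYv^{j+1}$. Its norm with the weight $\tau_j$ is at most $1$, so its norm with the weight $\tau_{j+1}$ is at most $e^{-N^{3/4}/50}$.
\item[(v)] The terms from cutting off closed components, which are $O(e^{-D/2})$.
\item[(vi)] The term from cutting off the open components, which is $O(N\ep^{1.15})$ by \eqref{eq:fin}.
\end{itemize}
In the norm $\|\cdot\|_{j+1}$, the terms (i)--(v) add up to at most $2\ep^2$. The total is therefore at most $\ep^{1.1}\le\ep_{j+1}$, which is \eqref{eq:ind} at the next stage.

\smallskip
\emph{Step 3: the first stage.} Take $N=N_0$ and $\tilde v=e_+$. This is an exact solution for the zero potential, and it corresponds to a harmonic polynomial in the plane. Carry out Step 2 with the single ring of Proposition \ref{layer}(2). The same list of terms gives \eqref{eq:ind} for $j=1$. The stated bounds on $v^1$ and $\kappa_1$ follow from $1\le A_-'\le C$.

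\smallskip
\emph{Step 4: the limit.} Consider the strip $|\Im s|\le\alpha\sinh1$. There the rings added at stage $j\ge1$ sum to at most $\eta_j^{1/2}=\exp(-\frac12R_j^{1/1100})$, and to at most $e^{-|\Re s|}$ where $|\Re s|\ge R_{j+1}$. By \eqref{eq:gap}, the $V^j$ converge uniformly in the strip to an even analytic function $V$ with
\[
|V(s)|\le C(N_0)\exp(-|s|^{1/1150}).
\]
Since $|\Im\sqrt{\zeta\cdot\zeta}|\le|\Im\zeta|$, the function $V(|x|)$ is real-analytic on $\RR^2$. Cauchy's estimates give the bounds on its derivatives, also after the rescaling to $\omega=1$ is undone. Clearly $\sup|V|\to0$ as $N_0\to\infty$.

By \eqref{eq:inc}, the functions \eqref{eq:ans} formed with $v^j$ converge to a function $\psi$, periodic in $t$, with $|\psi|\le C(N_0)(1+|x|)^{-\mu}$. It is nonzero, because $v_0(R_0)=1+o(1)$. By \eqref{eq:ind} it solves \eqref{eq:kh} in the sense of distributions on $\TT\times\RR^2$. Both $\psi$ and $V(x-a(t))\psi$ belong to $L^2(\TT\times\RR^2)$, so Duhamel's formula shows that $\psi$ is a solution in $C(\RR;L^2)$. This proves Theorem \ref{thm1}. \qed

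\subsection{Analyticity in time}\label{sub:an}

From now on $d\ge2$, the potential $V$ is supported in the ball $B=\{|y|\le r_0\}$, and $a(t)$ is a nonconstant real trigonometric polynomial. Suppose that $\psi$ is a Floquet bound state of \eqref{eq:kh}, and write
\[
\psi=\sum_n\psi_n(x)e^{-iE_nt},\qquad V(x-a(t))\psi=\sum_nf_n(x)e^{-iE_nt},\qquad E_n=\lambda+n .
\]
Then $(k\cdot k-E_n)\hat\psi_n=-\hat f_n$, and each $\hat f_n$ is entire of exponential type. Let $g(y,t)=V(y)\psi(y+a(t),t)$.

The proof of the next lemma follows the method of \cite{CT}, with translations in time as the underlying group.

\begin{Lemma}\label{entire}
For almost every $y$, the function $g(y,t)$ is entire in $t$. For every $T>0$, the supremum of $|g(y,t)|$ over $|\Im t|\le T$ belongs to $L^2(B)$.
\end{Lemma}

\begin{proof}
Let $u(y,t)=e^{i\lambda t}\psi(y+a(t),t)$, as an element of $L^2(\TT\times B)$. It suffices to show that its Fourier coefficients in $t$ decay faster than every exponential.

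The orbit of $\psi$ is precompact in $L^2$. Hence $e^{iS\Delta}\psi(t-S)\to0$ locally in $L^2$ as $S\to\infty$, uniformly in $t$. Duhamel's formula gives
\[
u(t)=-i\lim_{S\to\infty}\int_0^Se^{i\lambda s}K(t,s)Vu(t-s)\,ds,
\]
where $K(t,s)$ has the kernel $(4\pi is)^{-d/2}\exp\big(i(y-y'+a(t)-a(t-s))^2/4s\big)$ on $B\times B$. With $w=(a(t)-a(t-s))/2s$ we have
\[
K(t,s)=e^{is\,w\cdot w}\,1_B\,e^{iw\cdot y}e^{is\Delta}e^{-iw\cdot y}\,1_B .
\]
This is entire in $t$. In any horizontal strip $|w|\le C/(1+s)$, so $\|K\|\le C$ there. For $s\ge1$ we also have $K=(4\pi is)^{-d/2}\mathbf 1+O(s^{-d/2-1})$, where $\mathbf 1$ is the operator with kernel $1$.

If $d\ge3$, the integral therefore converges in norm. If $d=2$, it does so once the term $(4\pi is)^{-1}\mathbf 1$ is removed for $s\ge1$. The removed term acts on $e^{-int}$ through the multiplier $\int_1^Se^{iE_ns}ds/s$. For $E_n\ne0$ these multipliers converge uniformly, to limits that are $O(1/|E_n|)$. At most one index has $E_n=0$, and whatever it contributes is a single Fourier mode.

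In all cases, then, $u+Mu=u^\circ$, where $M$ is bounded and $u^\circ$ is a trigonometric polynomial in $t$. Let $\mathcal T_\sigma$ be translation by $\sigma$ in $t$. The family $M(\sigma)=\mathcal T_\sigma M\mathcal T_{-\sigma}$ is obtained by replacing $K(t,s)$ with $K(t+\sigma,s)$, so it extends to an entire family. Each $M(\sigma)$ is compact. Indeed, the integral over a compact range of $s>0$ is Hilbert--Schmidt, the remaining ranges are small in norm, and the multipliers above tend to zero.

Given $T$, let $P$ project onto so many Fourier modes that $\|(1-P)M(\sigma)\|\le\frac12$ for $|\sigma|\le T$. For real $\sigma$ in this range,
\[
\mathcal T_\sigma u=\big(1+(1-P)M(\sigma)\big)^{-1}\,\mathcal T_\sigma(u^\circ-PMu).
\]
The right side is analytic for $|\sigma|<T$, because $u^\circ-PMu$ is a trigonometric polynomial. Since $T$ is arbitrary, the claim follows.
\end{proof}

\subsection{Vanishing of all channel amplitudes}

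\begin{Proposition}\label{quad}
For every $n\in\ZZ$, the function $\hat f_n$ vanishes on the complex quadric $Q_n=\{k\in\CC^d:k\cdot k=E_n\}$.
\end{Proposition}

\begin{proof}
If $E_n>0$, then $\hat f_n$ vanishes on the real sphere, because $\hat\psi_n\in L^2$. By analytic continuation it vanishes on $Q_n$. We must extend this to the remaining channels.

Let $\be=(e'+ie'')/\sqrt2$, where $e',e''$ are real and orthonormal. For $\zeta\in\CC\setminus\{0\}$ put
\[
c_n(\zeta)=\hat f_n\Big(\zeta\be+\frac{E_n}{2\zeta}\,\bar\be\Big).
\]
The argument of $\hat f_n$ lies on $Q_n$. Every nonzero point of $Q_n$ has this form, because its real and imaginary parts are orthogonal. The vectors $\be$ for which $\be\cdot a(t)$ is not constant form a dense set. So it suffices to show that all $c_n$ vanish identically for such an $\be$.

We will use the following fact: if $c_n$ decays faster than every exponential as $\zeta\to+\infty$, then $c_n\equiv0$. To see this, note that $|c_n|\le Ce^{C|\zeta|}$ for $|\zeta|\ge1$. By the Phragm\'en--Lindel\"of theorem in the sectors $0\le\pm\arg\zeta\le3\pi/4$, the same decay holds on the rays $\arg\zeta=\pm2\pi/3$. These rays and the positive axis bound three sectors of opening less than $\pi$, so $c_n$ is bounded near infinity. It then has a zero of infinite order there.

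Fix $T>0$, and let $\zeta>0$ be large depending on $T$. We have
\[
c_n(\zeta)=\frac1{2\pi}\int_B\int_0^{2\pi}e^{iE_nw}\,e^{-i\zeta\be\cdot(y+a(t))}g(y,t)\,dt\,dy,\qquad w=t-\frac{\bar\be\cdot(y+a(t))}{2\zeta}.
\]
For $y\in B$ and $|\Im w|\le T$, the last relation has an analytic solution $t=t(w,y)=w+O(1/\zeta)$, with $t-w$ periodic. By Lemma \ref{entire} we may change variables and shift the contour to real $w$. This shows that the $c_n(\zeta)$ are the Fourier coefficients of a single function:
\[
h(w):=\int_Be^{-i\zeta\be\cdot(y+a(t))}g(y,t)\,\partial_wt\,dy=\sum_nc_n(\zeta)e^{-iE_nw}.
\]
Since $\zeta(a(t)-a(w))$ is bounded, there is a constant $C_T$ independent of $\zeta$ such that
\begin{equation}\label{eq:h}
|h(w)|\le C_T\exp\big(\zeta r_0+\zeta\,\Im(\be\cdot a(w))\big),\qquad|\Im w|\le T .
\end{equation}

Suppose first that $\be\cdot a(t)$ contains a term $e^{-ijt}$ with $j\ge1$. If not all $c_n$ vanish identically, let $n_*$ be the largest index for which $c_{n_*}\not\equiv0$. Then $H(w)=e^{iE_{n_*}w}h(w)$ is an analytic function of $e^{iw}$ in the unit disc, with value $c_{n_*}(\zeta)$ at the center. By \eqref{eq:h} for real $w$ and the maximum principle, $|H|\le C_Te^{r_1\zeta}$ in the disc, where $r_1=r_0+\max_{\RR}|a|$. We combine this with \eqref{eq:h} on the line $\Im w=T$, and use that $\log|H|$ is subharmonic. With a new constant $C_T$, we get
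\[
\log|c_{n_*}(\zeta)|\le C_T+r_1\zeta+\frac\zeta{2\pi}\int_0^{2\pi}\min\big(0,\Im(\be\cdot a(t+iT))\big)\,dt .
\]
The integral tends to $-\infty$ as $T\to\infty$. So $c_{n_*}$ decays faster than every exponential, and vanishes identically. This is a contradiction.

Suppose now that $\be\cdot a(t)$ contains no such term. Since $a$ is real, $\bar\be\cdot a(t)$ contains one, and the first case applies to $\bar\be$. For $E_n\ne0$ the two vectors describe the same curve on $Q_n$, so $c_n\equiv0$. Only an index with $E_n=0$ can remain, and then $h$ is the constant $c_n(\zeta)$. The function $\Im(\be\cdot a(w))$ is not bounded below on $\CC$. Hence \eqref{eq:h} again gives decay faster than every exponential, and $c_n\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{sub:pf2}

The polynomial $k\cdot k-E_n$ has no repeated factor. By Proposition \ref{quad}, the quotient $\hat f_n/(k\cdot k-E_n)$ is therefore entire. By \cite[Theorem 7.3.2]{Ho}, such a quotient is the Fourier transform of a distribution supported in the convex hull of $\mathrm{supp}\,f_n$. So every $\psi_n$ is supported in $|x|\le r_1$.

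For $u\in H^2$ with such support, $E\in\RR$ and $\sigma>0$, we have
\begin{equation}\label{eq:car}
\sigma\|e^{\sigma x_1}u\|\le2r_1\|e^{\sigma x_1}(\Delta+E)u\| .
\end{equation}
To prove this, take the Fourier transform in $x_2,\dots,x_d$. The conjugated operator factors as $(\partial_1-\sigma-\kappa)(\partial_1-\sigma+\kappa)$ with $\Re\kappa\ge0$. The first factor is bounded below by $\sigma$. The second is bounded below by $1/(2r_1)$ on functions supported in $[-r_1,r_1]$, as one sees by integrating from the appropriate end.

Apply \eqref{eq:car} to each $\psi_n$ and sum the squares. This gives, in $L^2(\TT\times\RR^d)$,
\[
\sigma\|e^{\sigma x_1}\psi\|\le2r_1\|V\|_\infty\|e^{\sigma x_1}\psi\| .
\]
Taking $\sigma$ large shows that $\psi=0$. Thus there is no Floquet bound state.

Ionization now follows by a standard argument. The Floquet operator $\mathcal K=-i\partial_t-\Delta+V(x-a(t))$ on $L^2(\TT\times\RR^d)$ has no eigenvalues. Let $\chi$ be the indicator function of a ball containing $\{|x|\le r_1\}$. For $V=0$, the cut-off resolvent of $\mathcal K$ at $\zeta$ is $\bigoplus_n\chi(-\Delta-n-\zeta)^{-1}\chi$. It is compact and continues analytically across $\RR\setminus\ZZ$, the summands having norm $O(|n|^{-1/2})$. By the analytic Fredholm theorem, $\chi(\mathcal K-\zeta)^{-1}\chi$ is bounded near every real point outside a closed countable set. That set has spectral projection zero. By Kato's theory of local smoothness \cite[Theorem XIII.30]{RS}, we have $\int\|\chi e^{-i\sigma\mathcal K}\Psi\|^2d\sigma<\infty$ for a dense set of $\Psi$.

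If $\mathcal U$ is the propagator of \eqref{eq:kh}, then $(e^{-i\sigma\mathcal K}\Psi)(t+\sigma)=\mathcal U(t+\sigma,t)\Psi(t)$. By Fubini's theorem, $\int_0^\infty\|\chi\psi(t)\|^2dt<\infty$ for a dense set of initial data $\psi_0$. For these data, Duhamel's formula gives
\[
\|\chi\psi(t)\|\le\|\chi e^{it\Delta}\psi_0\|+C\int_0^t\min(1,s^{-1})\,\|\chi\psi(t-s)\|\,ds .
\]
The first term tends to zero. So does the second, being a convolution of two $L^2$ functions. By unitarity the conclusion extends to all $\psi_0\in L^2$. \qed

\section{Further Discussion}

\subsection{Long-lived states}

The two theorems together show that complete ionization comes with no uniform rate. Let $V$ and $\psi$ be as in Theorem \ref{thm1}, and cut off the potential at $|x|=R$. By Theorem \ref{thm2}, the truncated system ionizes completely. By Duhamel's formula, however, its solution with initial value $\psi(\cdot,0)$ stays within $C|t|\exp(-R^{1/1200})$ of $\psi$ in $L^2$. Complete ionization is also not preserved under limits in the Schwartz topology, as one sees by using smooth cutoffs.

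\subsection{The role of the ladder}

The following comments are heuristic and were not used above. A single ring couples channel $0$ to channel $n$ through $J_n(\alpha\sqrt n)$, which is roughly $n^{-n/2}$. The radiation to be cancelled is only known to be exponentially small in $n$, so this coupling is far too weak. A reflection from a moving ring, on the other hand, changes the energy by an amount of order $\sqrt n$, as in Fermi acceleration. Channel $n$ is thus reached in about $\sqrt n$ reflections. Making each ring smaller by the factor $\eta$ costs only $\eta^{C\sqrt n}$, which is why the potential can decay rapidly.

\subsection{What is not proved}

Theorem \ref{thm1} uses the dimension and the polarization to reduce each channel to one radial function. It uses the threshold to keep the bound state polynomially large at the distant rings. We do not know whether Schwartz class examples exist in three dimensions, for linear polarization, or with exponential localization of the state. We also do not know the exact rate of decay of $V$ that separates the two theorems, and our proof of Theorem \ref{thm2} does not cover $d=1$.

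\begin{thebibliography}{99}

\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{CCLR} O. Costin, R. D. Costin, J. L. Lebowitz and A. Rokhlenko, \emph{Evolution of a model quantum system under time periodic forcing: conditions for complete ionization}, Comm. Math. Phys. 221 (2001), 1--26.

\bibitem{CLS} O. Costin, J. L. Lebowitz and C. Stucchio, \emph{Ionization in a 1-dimensional dipole model}, Rev. Math. Phys. 20 (2008), 835--872.

\bibitem{CLT} O. Costin, J. L. Lebowitz and S. Tanveer, \emph{Ionization of Coulomb systems in $\RR^3$ by time periodic forcings of arbitrary size}, Comm. Math. Phys. 296 (2010), 681--738.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Hu} M. Huang, \emph{Gamow vectors in a periodically perturbed quantum system}, J. Stat. Phys. 137 (2009), 569--592.

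\bibitem{MSW} P. D. Miller, A. Soffer and M. I. Weinstein, \emph{Metastability of breather modes of time-dependent potentials}, Nonlinearity 13 (2000), 507--568.

\bibitem{MS} J. S. M{\o}ller and E. Skibsted, \emph{Spectral theory of time-periodic many-body systems}, Adv. Math. 188 (2004), 137--221.

\bibitem{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I}, Ann. Scuola Norm. Sup. Pisa 20 (1966), 265--315.

\bibitem{Na} S. N. Naboko, \emph{Dense point spectra of Schr\"odinger and Dirac operators}, Theoret. and Math. Phys. 68 (1986), 646--653.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.

\bibitem{RCL} A. Rokhlenko, O. Costin and J. L. Lebowitz, \emph{Decay versus survival of a localized state subjected to harmonic forcing: exact results}, J. Phys. A 35 (2002), 8943--8951.

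\bibitem{Si} B. Simon, \emph{Some Schr\"odinger operators with dense point spectrum}, Proc. Amer. Math. Soc. 125 (1997), 203--208.

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.

\bibitem{Ya} K. Yajima, \emph{Resonances for the AC-Stark effect}, Comm. Math. Phys. 87 (1982), 331--352.

\end{thebibliography}
\end{document}
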